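# Linear-degree sum-of-squares lower bounds at the spectral threshold for sparse random graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

A random $d$-regular graph has chromatic number about $d/(2\ln d)$, but its spectrum only refutes $K$-colorability for $K$ up to about $\sqrt d/2+1$. We prove that for every $K\ge \sqrt d/2+6$, sum-of-squares (SoS) needs degree $\Omega(n)$ to refute $K$-colorability, with the exact coloring axioms. We prove similar sharp bounds for independent set and maximum cut, and for coloring $G(n,d/n)$. For independent set and maximum cut on these graphs, earlier lower bounds reached only constant degree. For coloring they reached only degree 2. The proof uses neither pseudo-calibration nor random matrix estimates.

## 1. Introduction

A *degree-$D$ pseudo-expectation* for polynomial equations $\{q_i=0\}$ is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $D$ such that

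- $\tilde{\mathbb E}1=1$;
- $\tilde{\mathbb E}f^2\ge0$ whenever $\deg f\le D/2$;
- $\tilde{\mathbb E}[fq_i]=0$ whenever $\deg f+\deg q_i\le D$.

Its existence rules out SoS refutations of degree $D$. A labeling of the vertices of a graph is described by the axioms
$$x_{v,a}^2=x_{v,a},\qquad x_{v,a}x_{v,b}=0\ \ (a\ne b),\qquad \sum_a x_{v,a}=1. \tag{1}$$
The *exact $K$-coloring axioms* are (1) with $a\in[K]$, together with $x_{u,a}x_{v,a}=0$ for all edges $uv$. Throughout, $d$ is fixed, and "whp" means with probability tending to 1 as $n\to\infty$.

### Previous results

Kothari and Manohar [KM] proved a logarithmic-degree lower bound for coloring $G(n,1/2)$ with $n^{1/2+\varepsilon}$ colors, when a vertex may receive several colors. They singled out the exact axioms and sparse random graphs as challenges. Potechin and Xu [PX] later treated the exact axioms on dense random graphs. For independent set with growing average degree, see [JPRTX, Xu].

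For constant $d$, the best results I know of are the following.

- **Coloring.** The threshold for degree-2 SoS is $(\frac12+o_d(1))\sqrt d$ colors [BKM, BT]. Linear-degree lower bounds are known for the weaker polynomial calculus [CRNPR].
- **Independent set.** Degree-$D$ SoS has value $\Omega(n/(\sqrt d\,D^4))$ on $G(n,d/n)$ [KPX]. This exceeds the true value only when $D$ is bounded in terms of $d$.
- **Maximum cut.** On random regular graphs, degree-4 SoS does not beat the spectral bound as $d\to\infty$ [MRX].
- **Conjectures.** The optimality of the spectral bounds among polynomial-time certificates is derived in [BBKMW, KY] from conjectures on hiding equitable partitions and lifts of Ramanujan graphs.

Linear-degree SoS lower bounds are known for random constraint satisfaction problems that support pairwise independent distributions [BCK, KMOW, CDX]. The coloring and cut constraints do not support such distributions.

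### New results

**Theorem 1 (coloring).** In each of the following cases there is $\delta=\delta(d)>0$ such that whp the exact $K$-coloring axioms of $G$ have a pseudo-expectation of degree at least $\delta n$.

1. $G$ is a random $d$-regular graph, $d\ge3$, and $K\ge\frac12\sqrt d+6$.
2. $G\sim G(n,d/n)$, $d$ is at least an absolute constant, and $K\ge\frac12\sqrt d+3\sqrt{\ln d}$.

In case 1, Hoffman's bound and Friedman's theorem [Fr] give a degree-2 refutation for every $K\le\frac12\sqrt d+1$ (see [BKM]). So raising the degree from 2 to $\delta n$ gains at most five colors. In case 2 the constant $\frac12$ is optimal by [BT].

Theorem 1 comes from a general construction. A *Ramanujan matrix of degree $\Delta$* is a $k\times k$ nonnegative integer matrix $M$ with row sums $\Delta$, together with a positive probability vector $p$, such that

- $p_aM_{ab}=p_bM_{ba}$ for all $a,b$;
- every eigenvalue of $M$ on the mean-zero subspace of $L^2(p)$ has absolute value at most $2\sqrt{\Delta-1}$.

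**Theorem 2 (equitable partitions).** Let $M$ be a Ramanujan matrix of degree $d\ge3$, and let $0<\varepsilon\le1/d$. There is $\delta>0$ such that whp a random $d$-regular graph has a pseudo-expectation of degree at least $\delta n$ for (1), with labels in $[k]\cup\{*\}$, that has the following properties for all $a,b\in[k]$.

1. It satisfies $x_{v,a}\prod_{u\in U}x_{u,b}=0$ for every set $U$ of $M_{ab}+1$ neighbors of $v$.
2. For all but $o(n)$ vertices $v$ and edges $uv$,
$$\tilde{\mathbb E}x_{v,a}=(1-\varepsilon)p_a,\qquad \tilde{\mathbb E}[x_{u,a}x_{v,b}]=(1-\varepsilon)^2p_aM_{ab}/d.$$

This is an unconditional SoS counterpart of the certification hardness predicted in [BBKMW, KY] for random regular graphs.

**Corollary 3.** Fix $d\ge3$ and $\varepsilon>0$. Let $q=\lfloor2\sqrt{d-1}\rfloor$, and let $q'\in\{q-1,q\}$ have the parity of $d$. For some $\delta>0$, whp the degree-$\delta n$ SoS relaxations on a random $d$-regular graph have
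$$\text{independence ratio}\ \ge\frac q{d+q}-\varepsilon,\qquad \text{cut fraction}\ \ge\frac12+\frac{q'}{2d}-\varepsilon .$$
On $G(n,d/n)$, the independent set relaxation of degree $\delta(d)n$ has value at least $(2-o_d(1))n/\sqrt d$ whp.

For regular graphs, the spectral upper bounds are the same expressions with $2\sqrt{d-1}$ in place of $q$ and $q'$. The bounds therefore agree to within $1/d+\varepsilon$, and to within $\varepsilon$ for infinitely many $d$. For example, the spectrum certifies independence ratio at most $4/9+o(1)$ when $d=5$, and cut fraction at most $4/5+o(1)$ when $d=10$. Improving either by any constant needs degree $\Omega(n)$.

The constants $\delta$ we obtain are very small, and we make no claim about dense graphs.

### Method

We consider Markov random fields in which correlations along long paths vanish exactly. We call them *nilpotent*.

Section 2 shows that a nilpotent field on a locally sparse graph gives a pseudo-expectation of linear degree. The local distributions are defined using closed sets, as in [BGMT, BCK, KMOW], and a loop expansion, as in [CC]. The positivity proof is different. We deform the field to a product measure and show that the moment matrix never becomes singular along the way.

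Section 3 shows that the natural field of a Ramanujan matrix can be made nilpotent by sacrificing an $\varepsilon$ fraction of the vertices.

## 2. Nilpotent systems give pseudo-expectations

A *system* on a graph $G$ consists of the following data.

- Each vertex $v$ has a finite probability space $(\Omega_v,\pi_v)$ of full support. Its elements $s_v$ are called *states*.
- Each edge $uv$ has a function $\psi_{uv}(s_u,s_v)\ge0$ whose mean in either argument is 1, for every value of the other.

In this section $\mathbb E$ denotes integration against the product of the $\pi_v$.

Let $L\ge2$. The system is *$L$-nilpotent* if for every path $v_0,\dots,v_L$,
$$\mathbb E_{s_{v_1},\dots,s_{v_{L-1}}}\prod_{i=1}^L\psi_{v_{i-1}v_i}\equiv1 .$$
In other words, the two ends of the Markov chain along the path are independent. Put $w_e=\psi_e-1$. Since $w_e$ has mean zero in each argument, an equivalent condition is that the same integral of $\prod_i w_{v_{i-1}v_i}$ vanishes.

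**Example.** Let $k\ge3$, and let $G$ have maximum degree at most $\Delta=(k-1)^2$. Orient the edges upward along a proper $(\Delta+1)$-coloring. The state of $v$ is a uniform color in $[k]$, together with a guess for the color of each in-neighbor. The guesses are drawn without replacement from an urn holding $k-1$ copies of each color other than that of $v$. The function $\psi_{uv}$ is $k$ times the indicator that the guess along $uv$ is right.

Two guesses agree with probability $(k-2)/(\Delta-1)=1/k$, so by symmetry they are independent. Every path with $2\Delta+1$ edges has an interior vertex at which both path edges point inward. So the system is nilpotent. This already handles about $\sqrt d$ colors. Section 3 is needed to reach $\sqrt d/2$.

Write $E(B)$ for the set of edges spanned by a vertex set $B$. Call $G$ *$(L,m)$-sparse* if its girth exceeds $24L$ and $|E(B)|\le(1+\frac1{12L})|B|$ whenever $|B|\le m$. Let $\mathcal V_D$ be the span of the functions on $\prod_v\Omega_v$ that depend on at most $D$ states.

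**Theorem 4.** Let $G$ be $(L,m)$-sparse, with maximum degree at most $\Delta$, and let it carry an $L$-nilpotent system. Let $1\le D\le m/(400L^2(\Delta+1))$. Then there is a linear functional $\tilde{\mathbb E}$ on $\mathcal V_{2D}$ with the following properties.

1. $\tilde{\mathbb E}1=1$, and $\tilde{\mathbb E}f^2\ge0$ for all $f\in\mathcal V_D$.
2. Its marginal on a vertex $v$ is $\pi_v$, and on an edge $uv$ it is $\psi_{uv}\pi_u\pi_v$.
3. Suppose $f$ depends only on $s_S$, with $|S|\le2D$, and vanishes whenever $\psi_e>0$ for all $e\in E(S)$. Then $\tilde{\mathbb E}f=0$.

### 2.1 Closed sets

Put $\theta=1-\frac1{6L}$ and $\rho(B)=\theta|E(B)|-|B|$. By sparsity, $\rho(B)\le-|B|/(12L)$ when $|B|\le m$. Call a set $C$ with $|C|\le m$ *closed* if $\rho(B)<\rho(C)$ for all $B\supsetneq C$ with $|B|\le m$.

*Every $S$ with $|S|\le m$ lies in a closed set of size at most $12L|S|$.* Indeed, let $C$ be an inclusion-maximal maximizer of $\rho$ among the supersets of $S$ of size at most $m$. Then $C$ is closed, and $-|S|\le\rho(S)\le\rho(C)\le-|C|/(12L)$.

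*The empty set, single vertices and single edges are closed.* This is clear for the empty set. If $B\neq\emptyset$ spans a forest, then $\rho(B)\le-\theta-|B|/(6L)$, with equality for trees. If $B$ spans a cycle and $|B|\le m$, then $|B|>24L$, so $\rho(B)<-2$. These two bounds prove the claim.

**Lemma 5.** Let $C$ be closed, let $C\cup S\subseteq B$ with $|B|\le m$, and let $f$ depend only on $s_S$. For $\Gamma\subseteq E(B)\setminus E(C)$ put
$$f_\Gamma=\mathbb E_{s_{B\setminus C}}\Big[f\prod_{e\in\Gamma}w_e\Big].$$
Then $f_\Gamma$ depends on at most $|S|$ states. If $S\subseteq C$ and $\Gamma\ne\emptyset$, then $f_\Gamma=0$.

*Proof.* Assume $f_\Gamma\ne0$. No vertex outside $C\cup S$ has $\Gamma$-degree 1, since integrating its state would give zero. Call a vertex outside $C\cup S$ *plain* if its $\Gamma$-degree is 2. By nilpotency, $\Gamma$ contains no path of $L$ edges whose interior vertices are all plain. By this and the girth bound, $\Gamma$ splits into *threads*: paths of fewer than $L$ edges, with plain interior and non-plain ends.

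Divide $\Gamma$ into pieces, two edges being in the same piece if they are connected in $\Gamma$ through vertices outside $C$. Fix a piece. Suppose it has

- $h$ edges, forming $\tau\ge1$ threads;
- $a$ edges that meet $C$;
- $u\ge1$ vertices outside $C$, of which $\sigma$ lie in $S$, and $b$ lie outside $S$ and have degree at least 3.

Put $x=h-u$. The $u$ vertices are connected by the $h-a$ edges that avoid $C$, so $x\ge a-1$. Adding these vertices to the closed set $C$ shows that $\theta h<u$. Hence
$$6x<h/L\le\tau .$$
Suppressing the plain vertices gives $x=\tau-b-\sigma$. Counting the ends of threads gives $2\tau\ge3b+\sigma+a$. Together these give
$$\tau\le3x+2\sigma-a .$$
The two displays imply $3x<2\sigma-a$.

If $\sigma=0$, then $x<0$ and so $\tau<0$, which is absurd. Thus every piece meets $S\setminus C$, which proves the second assertion.

Also $3(a-1)<2\sigma-a$, which forces $a\le\sigma$. Summing over the pieces, at most $|S\setminus C|$ vertices of $C$ meet $\Gamma$. The function $f_\Gamma$ depends only on these vertices and on $S\cap C$. ∎

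### 2.2 Proof of Theorem 4

For $t\in[0,1]$ and a function $f$ of $s_B$, define
$$Z^t_B(f)=\mathbb E\Big[f\prod_{e\in E(B)}(1+tw_e)\Big].$$
In the setting of Lemma 5, expanding the product gives, for every function $g$ of $s_C$,
$$Z_B^t(fg)=Z_C^t(f'g),\qquad\text{where } f'=\sum_\Gamma t^{|\Gamma|}f_\Gamma\in\mathcal V_{|S|}\text{ is a function of }s_C. \tag{2}$$
If $S\subseteq C$ then $f'=f$. Taking $C=\emptyset$ shows that $Z_B^t(1)=1$.

**Definition of the functional.** Let $f$ depend on $s_S$, with $|S|\le m/(24L)$. Set $\tilde{\mathbb E}_tf=Z_C^t(f)$, where $C\supseteq S$ is any closed set of size at most $m/2$. Two choices $C,C'$ agree, because by (2) both give $Z^t_{C\cup C'}(f)$.

Recall the Hoeffding decomposition $f=\sum_Tf^{=T}$. Here $f^{=T}$ depends only on $s_T$ and has mean zero in each of these states. If $f$ depends only on $s_S$, then only sets $T\subseteq S$ occur. So $f\mapsto\sum_T\tilde{\mathbb E}_tf^{=T}$ extends $\tilde{\mathbb E}_t$ linearly to $\mathcal V_{m/(24L)}$.

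The functional $\tilde{\mathbb E}=\tilde{\mathbb E}_1$ is normalized and has properties 2 and 3. It remains to prove positivity.

**Claim.** For $0\le t<1$, the form $(f,g)\mapsto\tilde{\mathbb E}_t[fg]$ is nondegenerate on $\mathcal V_D$.

Note that $1+tw_e\ge1-t>0$. Suppose that $f\ne0$ lies in the kernel of the form. Choose $S$ inclusion-maximal with $f^{=S}\ne0$. Choose a closed set $C$ that contains $S$ and all its neighbors, with $|C|\le12L(\Delta+1)D$. For $|T|\le D$ we have $|C\cup T|\le m/(24L)$, so $C\cup T$ lies in a closed set $B_T$ of size at most $m/2$.

Apply (2) to each $f^{=T}$, with $B=B_T$, and sum. We obtain a function $f'$ of $s_C$, *which lies in $\mathcal V_D$*, such that
$$\tilde{\mathbb E}_t[fg]=Z^t_C(f'g)\quad\text{for every function $g$ of }s_C .$$
Take $g=f'$. Since $f$ is in the kernel, $Z_C^t(f'^2)=0$, and therefore $f'=0$. So $\tilde{\mathbb E}_t[fg]=0$ for every function $g$ of $s_C$, whether or not $g\in\mathcal V_D$.

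Now take
$$g=f^{=S}\Big/\prod_{e:\,e\cap S\ne\emptyset}(1+tw_e).$$
Then
$$\tilde{\mathbb E}_t[f^{=T}g]=\mathbb E\Big[f^{=T}f^{=S}\prod_{e\in E(B_T\setminus S)}(1+tw_e)\Big].$$
For $T=S$ this is positive. If $T\ne S$ and $f^{=T}\ne0$, maximality gives a vertex in $S\setminus T$, and integrating its state gives zero. So $\tilde{\mathbb E}_t[fg]>0$. This contradiction proves the claim.

The closed sets do not depend on $t$, so the form is continuous in $t$. At $t=0$ it is the inner product of the product measure, which is positive definite. By the claim, no eigenvalue reaches zero for $t<1$. Hence the form is positive semidefinite at $t=1$. ∎

## 3. Nilpotent systems from Ramanujan matrices

**Theorem 6.** Let $M$ be a Ramanujan matrix of degree $\Delta\ge3$, and let $0<\varepsilon\le1/\Delta$. There is $L=L(M,\varepsilon)$ such that every graph of maximum degree at most $\Delta$ and girth greater than $24L$ carries an $L$-nilpotent system, with maps $c_v:\Omega_v\to[k]\cup\{*\}$, that has the following properties for all $a,b\in[k]$.

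1. $\Pr[c_v=a]=(1-\varepsilon)p_a$. Under $\psi_{uv}\pi_u\pi_v$, we have $\Pr[c_u=a,c_v=b]=(1-\varepsilon)^2p_aM_{ab}/\Delta$.
2. In any assignment of states with $c_v=a$, at most $M_{ab}$ neighbors $u$ of $v$ have $c_u=b$ and $\psi_{uv}>0$.
3. In any assignment of states, at most two neighbors $u$ of $v$ have $c_u=*$ and $\psi_{uv}>0$.

In the natural system for $M$, correlations along paths decay at rate $(\Delta-1)^{-1/2}$ per step. A little noise makes them square-summable over all paths from a vertex. We then cancel the long-range correlations exactly, using shared random bits that are read only at the noisy vertices.

### 3.1 The law at one vertex

**Lemma 7.** There are a finite probability space $(Y,\nu)$, a measure-preserving involution $y\mapsto\bar y$, a labeling $Y\to[k]$, and an exchangeable law $\mu$ on $Y^\Delta$ with marginals $\nu$, with the following properties.

1. Under $\mu$, all the $y_i$ have the same label $a$, which has law $p$. Exactly $M_{ab}$ of the $\bar y_i$ have label $b$.
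2. Let $H$ be the space of real mean-zero functions on $Y$. Define self-adjoint operators on $H$ by $Fh(y)=h(\bar y)$ and $Qh(y)=\mathbb E_\mu[h(y_2)\mid y_1=y]$. Then there is an orthogonal decomposition
$$H=H_{\rm in}\oplus H_{\rm out}\oplus H_2,\qquad FH_{\rm in}=H_{\rm out},\qquad QH_{\rm in}\subseteq H_{\rm out}.$$
3. The spaces $H_1=H_{\rm in}\oplus H_{\rm out}$ and $H_2$ are invariant under $F$ and $Q$. The spectral radius of $FQ$ is at most $(\Delta-1)^{-1/2}$ on $H_1$ and at most $(\Delta-1)^{-1}$ on $H_2$.

The splitting into incoming and outgoing functions is in the spirit of the boundary representations of free groups [KS].

*Proof.* First let $Y_0=\{(a,b):M_{ab}>0\}$, with measure $p_aM_{ab}/\Delta$. The involution swaps the coordinates, and the label is the first coordinate. To sample from $\mu_0$, draw $a\sim p$ and list, in uniformly random order, $M_{ab}$ copies of $(a,b)$ for each $b$. On the mean-zero space $H_0$ we have
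$$Q=\frac{\Delta\Pi-1}{\Delta-1},$$
where $\Pi$ is conditional expectation given the first coordinate.

Take an orthonormal basis of mean-zero eigenfunctions of $M$ in $L^2(p)$. For a member $\phi$ with eigenvalue $\lambda$, put $f(a,b)=\phi(a)$ and $g(a,b)=\phi(b)$. Then $\langle f,g\rangle=\lambda/\Delta\in(-1,1)$, so $f$ and $g$ span a plane. Moreover
$$Ff=g,\qquad Qf=f,\qquad Qg=\frac{\lambda f-g}{\Delta-1}.$$
These planes are mutually orthogonal. Let $H_{\rm lin}$ be their sum. On its orthogonal complement in $H_0$ we have $\Pi=0$, so $Q=-1/(\Delta-1)$ there.

Since $\lambda^2\le4(\Delta-1)$, there is $\beta\in\mathbb C$ with $|\beta|^2=1/(\Delta-1)$ and $\beta+\bar\beta=\lambda/(\Delta-1)$. Put $\iota=g-\beta f$. Using the Hermitian inner product,
$$Q\iota=\bar\beta F\iota,\qquad\langle\iota,F\iota\rangle=\frac\lambda\Delta(1+|\beta|^2)-\beta-\bar\beta=0 .$$
So $\iota$ and $F\iota$ form an orthogonal basis of the complexified plane. On this plane $FQ$ has the eigenvalue $\bar\beta$ and determinant $1/(\Delta-1)$. Both of its eigenvalues therefore have modulus $(\Delta-1)^{-1/2}$.

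To make this splitting real, we use two independent copies. Let $Y=Y_0^2$ and $\mu=\mu_0\otimes\mu_0$, and read the label from the first copy. Then
$$H=(H_0\otimes1)\oplus(1\otimes H_0)\oplus(H_0\otimes H_0).$$
Identify $h+ih'\in H_{\rm lin}\otimes\mathbb C$ with $h\otimes1+1\otimes h'$. This is a real isometry that commutes with $F$ and $Q$. Call its image $H_1$. Let $H_{\rm in}$ be the image of the complex span of the vectors $\iota$, and let $H_{\rm out}=FH_{\rm in}$.

The complement $H_2$ consists of two copies of $H_0\ominus H_{\rm lin}$ and of $H_0\otimes H_0$. On the last of these, $FQ$ is a tensor square. So the spectral radius is at most $1/(\Delta-1)$ on all three. ∎

### 3.2 Coefficients that cancel long paths

A *route of length $\ell$* is a directed path $P=(e_0,\dots,e_\ell)$, listed by its $\ell+1$ edges. For $\ell\ge1$, a *subdivision* of $P$ is a choice of indices $0=i_0<\dots<i_s=\ell$. Its *blocks* are the routes $P_j=(e_{i_{j-1}},\dots,e_{i_j})$.

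Let $r\ge2$ be an integer, to be chosen depending only on $M$ and $\varepsilon$. Set
$$c=2\Delta^{r+1},\quad L_0=2rc,\quad R=L_0+1,\quad L_1=2L_0+4R+2,\quad L_2=L_1+4R,\quad L=L_2+3 .$$
From now on the girth exceeds $24L$, and all routes have length at most $L$.

Greedily give the edges *priorities* in $[c]$, so that the edges of any route of length at most $r$ have distinct priorities. A *window* is a route of length $r$ whose edge of highest priority is its first or its last. Put $\mathrm{ok}(P)=1$ if $P$ contains no window, and $\mathrm{ok}(P)=0$ otherwise. Define $\omega$ recursively on routes of positive length by
$$\mathrm{ok}(P)=\sum_{\text{subdivisions}}\ \prod_j\omega(P_j). \tag{3}$$
This is the inversion that underlies the Goulden–Jackson cluster method [GJ]. Both $\mathrm{ok}$ and $\omega$ are invariant under reversal.

**Lemma 8.** Let $P$ have length $\ell\ge1$.

1. $\omega(P)=1$ if $\ell=1$, and $\omega(P)=0$ if $2\le\ell<r$.
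2. $|\omega(P)|\le1$.
3. $\mathrm{ok}(P)=\omega(P)=0$ if $\ell\ge L_0$.

*Proof.* Part 1 follows by induction, since routes of length less than $r$ contain no window.

For part 2, let $U$ be the upper triangular matrix with $U_{ij}=\mathrm{ok}(e_i,\dots,e_j)$ for $i\le j$. By (3), the entries of $U^{-1}$ above the diagonal are $-\omega(e_i,\dots,e_j)$. Let $y$ be the last column of $U^{-1}$, and let $\Sigma_i=\sum_{j\ge i}y_j$. Row $i$ of $U$ is the indicator of an interval $[i,j(i))$, with $i<j(i)\le\ell+1$. Therefore
$$\Sigma_{\ell+1}=0,\qquad\Sigma_\ell=1,\qquad\Sigma_i=\Sigma_{j(i)}\quad(i<\ell).$$
So every $\Sigma_i$ is 0 or 1, and $|\omega(P)|=|\Sigma_0-\Sigma_1|\le1$.

For part 3, start at position $rc$. As long as possible, move to a position of higher priority at distance at most $r$. After fewer than $c$ moves we reach a position $j\in[r,\ell-r]$ whose priority is the strict maximum on $[j-r,j+r]$. The route $(e_j,\dots,e_{j+r})$ is a window, so $\mathrm{ok}(P)=0$.

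No window in $P$ has position $j$ in its interior. Hence $U_{ii'}=U_{ij}U_{ji'}$ for $i<j<i'$. In (3) for the route $(e_i,\dots,e_{i'})$, the subdivisions that cut at $j$ already sum to $U_{ij}U_{ji'}$. So the remaining subdivisions, each of which has a block straddling $j$, sum to zero. Induction on $i'-i$ now gives $\omega(e_i,\dots,e_{i'})=0$ whenever $i<j<i'$. ∎

### 3.3 Realizing the coefficients with random bits

Put $\eta=\varepsilon/2$. For $\ell\ge1$ define the self-adjoint operator
$$W_\ell=(1-2\eta)^\ell\,Q(FQ)^{\ell-1}.$$
It maps $H_{\rm in}$ into $H_{\rm out}$ and preserves $H_2$. Also $W_{\ell'}FW_\ell=W_{\ell+\ell'}$.

A *turn* is a route $(e,e')$ of length 1. Its *vertex* is the common end of $e$ and $e'$. A route $P$ of length $\ell\ge2$ has two distinct *end turns*, $\gamma=(e_0,e_1)$ and $\gamma'=(e_\ell,e_{\ell-1})$. By the girth bound, they determine $P$. Put
$$X(P)=\omega(P)(1-\eta)^{2-\ell}\,W_\ell .$$
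By Lemma 8, $X(P)=0$ unless $r\le\ell<L_0$. Call the routes with $r\le\ell<L_0$ *active*.

**Lemma 9.** Let $r$ be large enough in terms of $M$ and $\varepsilon$. There is a finite family $z$ of independent uniform signs, called *bits*, each with a *home* vertex. For each turn $\gamma$ there is a mean-zero $H$-valued function $\Phi_\gamma(z)$. These can be chosen so that:

1. $\Phi_\gamma$ depends only on bits whose homes are within distance $L_0$ of the vertex of $\gamma$;
2. $|\Phi_\gamma(z)(y)|\le\eta/\Delta^2$ for all $z$ and $y$;
3. if $P$ has length at least 2 and end turns $\gamma,\gamma'$, then
$$\mathbb E_z\big[\langle h,\Phi_\gamma\rangle\,\Phi_{\gamma'}\big]=X(P)h\qquad\text{for all }h\in H_{\rm in}\oplus H_2 .$$

*Proof.* We use the following standard fact.

> For every real vector $b$ there is a mean-zero function $g$ of independent signs $z_i$ with $\mathbb E[gz_i]=b_i$ for all $i$ and $\|g\|_\infty\le\sqrt3\,\|b\|_2$.

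Indeed, Khintchine's inequality gives $\mathbb E|\sum a_iz_i|\ge\|a\|_2/\sqrt3$. So the functional $\sum a_iz_i\mapsto\langle a,b\rangle$ has norm at most $\sqrt3\|b\|_2$ with respect to $L^1$. Extend it by Hahn–Banach, and take the odd part of the function that represents it.

Fix $\kappa$ with $(1-2\eta)/(1-\eta)<\kappa<1$. Implied constants below depend only on $M$ and $\varepsilon$. By Lemmas 7 and 8,
$$\|X(P)|_{H_1}\|=O\big(\kappa^\ell(\Delta-1)^{-\ell/2}\big),\qquad\|X(P)|_{H_2}\|=O\big(\kappa^\ell(\Delta-1)^{-\ell}\big).$$
At most $2(\Delta-1)^{\ell-1}$ routes of length $\ell$ have a given end turn. Summing over the active routes with a given end turn,
$$\sum_P\Big(\|X(P)|_{H_1}\|^2+\|X(P)|_{H_2}\|\Big)=O(\alpha^4),\qquad\text{where }\alpha=\kappa^{r/4}. \tag{4}$$

Fix orthonormal bases $(h_i^{\rm in})$, $(h_i^{\rm out})$ and $(h_i)$ of $H_{\rm in}$, $H_{\rm out}$ and $H_2$. We set
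$$\Phi_\gamma=\alpha\sum_iz_{\gamma,i}\,h^{\rm in}_i+\sum_ig_{\gamma,i}\,h_i^{\rm out}+\sum_i\hat g_{\gamma,i}\,h_i ,$$
with the ingredients defined as follows.

*The part in $H_1$.* Each $z_{\gamma,i}$ is a bit whose home is the vertex of $\gamma$. The function $g_{\gamma',j}$ depends only on the bits $z_{\gamma,i}$ for which $\gamma,\gamma'$ are the end turns of an active route $P$. We choose it by the fact above, with
$$\mathbb E[g_{\gamma',j}\,z_{\gamma,i}]=\alpha^{-1}\langle X(P)h_i^{\rm in},h_j^{\rm out}\rangle .$$
By (4), $\|g_{\gamma',j}\|_\infty=O(\alpha)$.

*The part in $H_2$.* Create a new bit for each unordered pair $\{(\gamma,i),(\gamma',j)\}$ in which $\gamma,\gamma'$ are the end turns of an active route $P$. Its home is the vertex of either turn. The number $\langle X(P)h_i,h_j\rangle$ depends only on the unordered pair. Write it as a product of two reals of equal absolute value, and assign one factor to each member of the pair.

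The function $\hat g_{\gamma,i}$ depends only on the bits of the pairs that contain $(\gamma,i)$. We choose it by the fact above, with the assigned factors as its linear coefficients. By (4), $\|\hat g_{\gamma,i}\|_\infty=O(\alpha^2)$.

For the end turns of any route $P$, the functions $\hat g_{\gamma,i}$ and $\hat g_{\gamma',j}$ have mean zero. They share exactly one bit if $P$ is active, and none otherwise. So $\mathbb E[\hat g_{\gamma,i}\hat g_{\gamma',j}]=\langle X(P)h_i,h_j\rangle$.

The two parts use disjoint bits. Property 3 for $h=h_i$ follows. For $h=h_i^{\rm in}$, it follows from $\langle h,\Phi_\gamma\rangle=\alpha z_{\gamma,i}$, $\gamma\ne\gamma'$ and $X(P)H_{\rm in}\subseteq H_{\rm out}$. Property 1 holds by construction. Finally $|\Phi_\gamma(z)(y)|=O(\alpha)$, which gives property 2 for large $r$. ∎

Fix such an $r$.

### 3.4 The system

For an edge $e$, let $J_e$ be the set of bits whose homes are within distance $R$ of both ends of $e$. Then $\Phi_{(e,e')}$ depends only on bits in $J_{e'}$. We also have:

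> (∗) Along any route, the edges $e$ for which $J_e$ contains a given bit are consecutive, and there are at most $2R$ of them.

To see this, take two vertices of the route within distance $R$ of the bit's home. By the girth bound, the segment between them lies in the union of their geodesics to the home.

The state of a vertex $v$ contains a *type* in $\{0,1,2\}$. For each edge $e\ni v$ it also contains a *port* $(y_e,z_e)\in Y\times\{\pm1\}^{J_e}$. Let $\nu_e$ be the product of $\nu$ and the uniform law on $\{\pm1\}^{J_e}$. The state is sampled as follows.

- **Type 0, with probability $1-2\eta$.** The $y_e$ are the first $\deg v$ coordinates of a sample from $\mu$. The state also records the label of this sample, and $c_v$ is that label. Independently, draw one uniform assignment of all the bits, and let each $z_e$ be its restriction to $J_e$.
- **Type 1, with probability $\eta$.** The $y_e$ are independent with law $\nu$. The $z_e$ are drawn as in type 0. Set $c_v=*$.
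- **Type 2, with probability $\eta$.** Set $c_v=*$. With respect to $\prod_{e\ni v}\nu_e$, the ports have density
$$1+\eta^{-1}\sum_{e\ne e'}\Phi_{(e,e')}(z_{e'})(y_e).$$

The last density is positive by Lemma 9(2). Each summand has mean zero in each of its two ports. So under every type, each port has law $\nu_e$. In particular, *the type is independent of any single port*. We discard states of probability zero.

For $e=uv$, let $\psi_e=1/\nu_e(y,z)$ if the ports of $u$ and $v$ on $e$ are $(y,z)$ and $(\bar y,z)$. Otherwise let $\psi_e=0$. This defines a system. Given the ports on an edge, the types of its two ends are independent and have their original laws. With Lemma 7(1), this gives properties 1 and 2 of Theorem 6.

**Lemma 10.** This system is $(L_2+1)$-nilpotent.

*Proof.* Let $\mathcal Z_e$ be the space of mean-zero functions of $z_e$. The mean-zero functions of a port split orthogonally into three *sectors*: $H$, $\mathcal Z_e$ and $H\otimes\mathcal Z_e$.

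Consider a turn $(e,e')$ at $v$. For $\zeta\in\mathcal Z_e$, let $\zeta'$ be its average over the bits outside $J_{e'}$. Averaging over the three types shows that conditional expectation from the port on $e$ to the port on $e'$ acts by
$$\begin{aligned}
h&\longmapsto(1-2\eta)\,Qh+\langle h,\Phi_{(e,e')}\rangle&&\in H\oplus\mathcal Z_{e'},\\
\zeta&\longmapsto\mathbb E_z[\zeta\,\Phi_{(e',e)}]+(1-\eta)\,\zeta'&&\in H\oplus\mathcal Z_{e'},\\
h\otimes\zeta&\longmapsto(1-2\eta)\,Qh\otimes\zeta'&&\in H\otimes\mathcal Z_{e'} .
\end{aligned} \tag{5}$$
Crossing an edge applies $F$ to the variable $y$ and leaves the bits alone.

For a route $P=(e_0,\dots,e_\ell)$, let $T(P)$ be the composition of the $\ell$ maps (5), with an edge crossing between consecutive ones. This is the conditional expectation operator, in the Markov chain along $P$, between the inner ports on $e_0$ and $e_\ell$. Its adjoint is the operator of the reversed route. It suffices to prove that $T(P)=0$ when $\ell=L_2$.

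Expand $T(P)$ into terms by choosing a sector on each edge. By (5), the sector $H\otimes\mathcal Z$ is never entered or left. By (∗), a term that avoids $H$ on more than $2R$ consecutive edges is zero.

Let $A(P):H\to H$ be the sum of the terms that start and end in $H$. Let $N(P)$ be the single term that uses $H$ on $e_0$ and $e_\ell$, and $\mathcal Z$ in between. Cutting at the edges where the sector is $H$ gives
$$A(P)=\sum_{\text{subdivisions}}N(P_s)\,F\cdots F\,N(P_1). \tag{6}$$
If $\ell=1$, then $N(P)=W_1$. If $\ell\ge2$ and the end turns are $\gamma,\gamma'$, then
$$N(P)h=(1-\eta)^{\ell-2}\,\mathbb E_z\big[\langle h,\Phi_\gamma\rangle\Phi_{\gamma'}\big].$$
This uses (∗): a bit on which both $\Phi_\gamma$ and $\Phi_{\gamma'}$ depend belongs to all of $J_{e_1},\dots,J_{e_{\ell-1}}$, so it is not averaged out on the way.

Put $H'=H_{\rm in}\oplus H_2$. By Lemma 9(3), $N(P)=\omega(P)W_\ell$ on $H'$, for all $\ell\ge1$. The space $H'$ is invariant under $FW_\ell$. So (3) and (6) give
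$$A(P)=\mathrm{ok}(P)\,W_\ell\quad\text{on }H'.$$
We finish in three steps.

*Step 1: $\ell\ge L_0$.* By Lemma 8, $A(P)$ vanishes on $H'$. So does its adjoint, by reversing the route. Hence the range of $A(P)$ lies in $H_{\rm out}$.

*Step 2: $\ell\ge L_1$.* In a nonzero term of (6), every block has length at most $2R+1$. Group the terms by the block $P'$ that contains both $e_{j-1}$ and $e_j$, where $j=L_0+2R+1$. Each group sums to
$$A(P_+)\,F\,N(P')\,F\,A(P_-),$$
where $P_-$ and $P_+$ both have length at least $L_0$. By Step 1, $FA(P_-)$ has range in $H_{\rm in}$. The operator $FN(P')$ preserves $H_{\rm in}$, and $A(P_+)$ vanishes on it. So $A(P)=0$.

*Step 3: $\ell=L_2$.* In a nonzero term of $T(P)$, the first edge with sector $H$ has index at most $2R$, and the last has index at least $\ell-2R$. Group the terms by these two indices. Each group has a factor $A(P'')$, with $P''$ of length at least $L_1$. So $T(P)=0$. ∎

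### 3.5 Limiting the number of starred neighbors

It remains to obtain property 3. Let $\sigma_v$ be the indicator that $c_v=*$. It is Bernoulli$(\varepsilon)$ and independent of any single port of $v$.

Add to the state of $v$ an independent vector $\xi_v\in\{0,1\}^{\{e\ni v\}}$, distributed as follows. Each vector of weight two has probability $\varepsilon^2$. Each vector of weight one has probability $\varepsilon-(\deg v-1)\varepsilon^2$. The zero vector has the remaining probability. This is a probability distribution because $\varepsilon\le1/\Delta$. Its coordinates are pairwise independent and Bernoulli$(\varepsilon)$.

Put $\chi(1,1)=1/\varepsilon$, $\chi(0,0)=1/(1-\varepsilon)$, and $\chi(0,1)=\chi(1,0)=0$. For $e=uv$, replace $\psi_e$ by
$$\psi_e\cdot\chi(\xi_{u,e},\sigma_v)\,\chi(\xi_{v,e},\sigma_u).$$
Since $\sigma_v$ is independent of the port of $v$ on $e$,
$$\mathbb E_{s_v}\big[\psi_e\,\chi(\xi_{u,e},\sigma_v)\big]=1, \tag{7}$$
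where $s_v$ denotes the old state. So we again have a system. The edge marginals of the old states are unchanged, and properties 1 and 2 persist. Property 3 holds because $\xi_v$ has weight at most two.

To check nilpotency, take a path $v_0,\dots,v_L$ and integrate in three stages.

1. Integrate $\xi_{v_1},\dots,\xi_{v_{L-1}}$. By pairwise independence, this removes every factor $\chi$ except the two that involve $\xi_{v_0}$ and $\xi_{v_L}$.
2. Integrate the old states of $v_2,\dots,v_{L-2}$. By Lemma 10, this removes the $L-2=L_2+1$ middle factors $\psi_e$.
3. Integrate the old states of $v_1$ and $v_{L-1}$. By (7), the result is 1.

So the new system is $L$-nilpotent. This proves Theorem 6. ∎

## 4. Proofs of the main results

### 4.1 Random graphs

We use two standard first-moment facts. Both hold for random $d$-regular graphs and for $G(n,d/n)$.

- For each $\gamma>0$ there is $\gamma'>0$ such that whp every set $B$ of at most $\gamma'n$ vertices spans at most $(1+\gamma)|B|$ edges. (The expected number of violating sets of size $s$ is at most $(C_{d,\gamma}(s/n)^\gamma)^s$.)
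- For each fixed $g$, whp there are at most $\ln n$ cycles of length at most $g$. No two of them meet or are joined by an edge.

Delete one vertex from each cycle of length at most $24L$. This gives:

> (†) For each fixed $L$, whp deleting an independent set of at most $\ln n$ vertices leaves an $(L,m)$-sparse graph with $m=\Omega_{d,L}(n)$.

For $G(n,d/n)$ with $d$ large, put $\Delta_d=\lfloor d+10\sqrt{d\ln d}\rfloor$. We also need:

> (‡) Whp at most $d^{-10}n$ vertices have degree above $\Delta_d$, and they induce a 3-colorable graph.

By Chernoff's bound, the expected number of these vertices is at most $d^{-30}n$. The variance is $O_d(n)$, so the first assertion follows from Chebyshev's inequality.

For $s\le d^{-10}n$, the expected number of $s$-sets that span at least $3s/2$ edges is at most
$$\Big(\frac{en}s\Big)^s\Big(\frac{esd}{3n}\Big)^{3s/2}\le\Big(e\,d^{3/2}\sqrt{s/n}\Big)^s .$$
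These bounds sum to $o(1)$. So whp every subgraph on at most $d^{-10}n$ vertices has a vertex of degree at most 2. Every such subgraph is therefore 3-colorable.

### 4.2 Proof of Theorem 2

Take $L$ from Theorem 6, with $\Delta=d$. Give the label $*$ to the vertices deleted in (†). Apply Theorems 6 and 4 to the remaining graph, with $D=\Omega(n)$, and substitute $x_{v,a}=\mathbf 1[c_v=a]$.

A polynomial of degree $j$ becomes an element of $\mathcal V_j$, and the axioms (1) hold identically. Property 1 follows from Theorem 6(2) and Theorem 4(3). Property 2 follows from Theorem 6(1) and Theorem 4(2). ∎

### 4.3 Proof of Theorem 1

We first prove a deterministic statement.

**Proposition 11.** For every $\Delta\ge3$ there are $L$ and $\delta'>0$ such that the following holds for all large $m$. Let $G$ be $(L,m)$-sparse with maximum degree at most $\Delta$, and let $K\ge\frac12\sqrt\Delta+\frac{17}4$ be an integer. Then the exact $K$-coloring axioms of $G$ have a pseudo-expectation of degree at least $\delta'm$.

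*Proof.* Let $j=\lceil\frac12\sqrt\Delta+\frac14\rceil\ge2$, $k=j+1$ and $q=4j-1$. Then $k+3\le K$ and $jq\ge\Delta$. Let $M$ be the $k\times k$ matrix with zero diagonal and all other entries equal to $q$, and let $p$ be uniform. The row sums are $jq$, and the only nontrivial eigenvalue is $-q$. Since
$$4(jq-1)-q^2=q-4\ge0,$$
$M$ is a Ramanujan matrix. Apply Theorem 6 with $\varepsilon=1/(jq)$, and then Theorem 4 with the largest permitted integer $D$.

We decode states into colors. A vertex with $c_v\ne*$ receives the color $c_v$. The starred vertices are processed class by class along a fixed proper $(\Delta+1)$-coloring of $G$. Each takes the first of three new colors that no earlier starred neighbor has taken. If all three are taken, it takes the first.

The color of $v$ depends only on the states within distance $\Delta$ of $v$. There are at most $b=(\Delta+1)^\Delta$ of these. Let $x_{v,a}$ be the indicator that $v$ receives the color $a$. The axioms (1) hold identically, and a monomial of degree $i$ depends on at most $bi$ states.

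Let $uv$ be an edge, and suppose $\psi_e>0$ on all edges that meet $u$ or $v$. Then $u$ and $v$ receive different colors:

- if neither is starred, by Theorem 6(2) and $M_{aa}=0$;
- if exactly one is starred, because the two palettes are disjoint;
- if both are starred, because by Theorem 6(3) the later one has a free color.

So Theorem 4(3) gives the edge axioms, and Theorem 4(1) gives positivity, both up to degree $2\lfloor D/b\rfloor$. ∎

For a random $d$-regular graph, give one extra color to the independent set in (†), and apply Proposition 11 to the rest. This works for all $K\ge\frac12\sqrt d+\frac{21}4$.

For $G(n,d/n)$, use three more colors on the vertices in (‡), and take $\Delta=\Delta_d$. We have $\sqrt{\Delta_d}\le\sqrt d+5\sqrt{\ln d}$. So it suffices that $K\ge\frac12\sqrt d+\frac52\sqrt{\ln d}+9$, which follows from the hypothesis when $d$ is large. ∎

### 4.4 Proof of Corollary 3

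Apply Theorem 2, with a small enough noise parameter, to the matrices
$$\begin{pmatrix}0&d\\q&d-q\end{pmatrix}\ \text{ with }p=\frac{(q,d)}{d+q},\qquad\qquad\frac12\begin{pmatrix}d-q'&d+q'\\d+q'&d-q'\end{pmatrix}\ \text{ with }p=\Big(\frac12,\frac12\Big).$$
Their nontrivial eigenvalues are $-q$ and $-q'$, so both are Ramanujan. In both cases put $x_v=x_{v,1}$. In the first case, property 1 of Theorem 2 gives the axioms $x_ux_v=0$ on edges. In both cases, property 2 gives the stated value.

For $G(n,d/n)$, set $x_v=0$ on the vertices in (†) and (‡). On the rest, apply Theorems 6 and 4 to the first matrix, with $\Delta_d$ in place of $d$ and $q=\lfloor2\sqrt{\Delta_d-1}\rfloor$. The value is $(2-o_d(1))n/\sqrt d$. ∎
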